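\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[subsection]{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\size}{size}
\begin{document}

\title{Optimal bounds in the Green--Ruzsa theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite subset of an abelian group with $|A+A|\leq K|A|$. We show that $A$ lies in a proper coset progression of dimension at most $2K-2$ and size at most $e^{CK}|A|$. The dimension is best possible for every $K$, and the size is best possible up to the value of $C$. When properness is not required we determine the optimal size exactly for all large $K$. It has order $4^K|A|/K$, and it is attained together with the optimal dimension.
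\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an abelian group and let $K\geq1$ be real. A finite non-empty set $A\subseteq G$ has \emph{doubling at most $K$} if $|A+A|\leq K|A|$. A \emph{coset progression} of \emph{dimension} $d$ is a set
\[ Q=\{v_0+l_1v_1+\dots+l_dv_d : 0\leq l_i<L_i\}+H, \]
where $H$ is a finite subgroup of $G$. Its \emph{size} is $\size(Q)=L_1\cdots L_d|H|$, and it is \emph{proper} if $|Q|=\size(Q)$.

Extending Freiman's theorem \cite{freiman}, Green and Ruzsa \cite{GR} showed that a set of doubling at most $K$ lies in a coset progression of dimension $O(K^4\log 2K)$ and size $\exp(O(K^4\log^2 2K))|A|$. They make properness part of the definition. We keep it separate, since covering arguments do not automatically provide it and since it turns out to affect the optimal bound.

Schoen \cite{schoen} obtained dimension $K^{1+o(1)}$ and size $\exp(K^{1+o(1)})|A|$ in the integers. The work of Sanders \cite{sanders,sanders-survey}, combined with Chang's covering argument \cite{chang}, gives dimension $K\log^{O(1)}K$ and size $\exp(K\log^{O(1)}K)|A|$ in every abelian group, and a recent theorem of Raghavan \cite{raghavan} allows the powers of the logarithm to be lowered. Cwalina and Schoen \cite{CS} obtained a dimension linear in $K$, with a much larger size.

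More is known in groups of bounded exponent. Following Green and Tao \cite{GT}, Even-Zohar \cite{EZ} found the optimal size in $\F_2^m$, and Even-Zohar and Lovett \cite{EZL} treated $\F_p^m$. Jing, Kong and Roy \cite{JKR} proved that in exponent $r$ the set $A$ generates a group of order at most $r^{(2+o(1))K}|A|$; they report that Fox and Pham have announced the same bound.

Our first theorem removes all the logarithms, in every abelian group, and gives the exact dimension.

\begin{theorem}\label{thm-proper}
Let $K\geq1$, and let $A\subseteq G$ have doubling at most $K$. Then $A$ is contained in a proper coset progression of dimension at most $2K-2$ and size at most $e^{CK}|A|$, where $C$ is an absolute constant.
\end{theorem}

Without properness we can find the exact size as well. Put $t=\lfloor 2K\rfloor$ and
\begin{equation}\label{def-f}
f(K)=\begin{cases}
\dfrac{9\cdot2^{t-3}}{t^2+t}\,K & \text{if } \dfrac t2\leq K<\dfrac t2+\dfrac1{t+1},\\[12pt]
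\dfrac{2^{t+1}}{t^2+t+2}\,K & \text{if } \dfrac t2+\dfrac1{t+1}\leq K<\dfrac{t+1}2.
\end{cases}
\end{equation}
We call these the \emph{short} and the \emph{long} range of $K$. In both, $f(K)$ has order $4^K/K$.

\begin{theorem}\label{thm-exact}
There is an absolute constant $K_0$ such that the following holds for every $K\geq K_0$. If $A\subseteq G$ has doubling at most $K$, then $A$ is contained in a coset progression of dimension at most $\lfloor 2K\rfloor-2$ and size at most $f(K)|A|$. Neither bound can be lowered, even if the other is discarded.
\end{theorem}

The two theorems together give dimension at most $2K-2$ and size $O(4^K/K)|A|$ for all $K\geq1$. In the long range $f$ agrees with Even-Zohar's function, so that no abelian group is worse than $\F_2^m$. In the short range $f$ exceeds his function by a factor $\frac98+o(1)$, because of an example in $\Z/3\Z\times\F_2^m$. We do not determine the best constant $C$ in Theorem \ref{thm-proper}; see \S\ref{sec-remarks}.

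The argument runs as follows.

\textbf{Step 1} (Covering, \S\ref{sec-cover}). The set $A$ is covered by $2K+O(K/\log^5K)$ translates of a progression of negligible dimension and size.

\textbf{Step 2} (Stability, \S\ref{sec-stab}). If about $2K$ translates are really needed, then $A$ almost fills a union of about $2K$ cosets of a finite subgroup.

\textbf{Step 3} (The exact size, \S\ref{sec-exact}). For such a set, coincidences between sums of two cosets can be traded for savings in the progression. This gives the upper bounds in Theorem \ref{thm-exact}.

\textbf{Step 4} (Properness, \S\S\ref{sec-dim}--\ref{sec-proper}). Starting again from Step 1, we remove the surplus dimensions. We then choose generators at random to obtain properness, with no increase in dimension and only an exponential loss in size. This gives Theorem \ref{thm-proper}.

\emph{Notation and Tools.} Implied constants are absolute. A \emph{centred progression} is a coset progression $P=\{\sum l_iv_i:|l_i|\leq L_i\}+H$ with positive integers $L_i$; we call $\prod[-L_i,L_i]$ its \emph{box}. The $m$-fold sumset $mP$ is centred, and $\size(mP)\leq m^{\dim P}\size(P)$. If $Q$ is any coset progression, then $Q-Q$ is centred, of dimension at most $\dim Q$ and size at most $2^{\dim Q}\size(Q)$. Under addition of progressions, dimension is subadditive and size is submultiplicative. For a finite set $T$ we write $\Sigma_m(T)=\{\sum_{v\in T}c_vv: c_v\in\Z,\ |c_v|\leq m\}$.

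We use the following standard facts, for which see \cite{TV}. If $A$ has doubling at most $K$ then $|kA-lA|\leq K^{k+l}|A|$ (Pl\"unnecke--Ruzsa). For any finite non-empty $A,B$ there is $X\subseteq A$ with $|X|\leq|A+B|/|B|$ and $A\subseteq X+B-B$ (Ruzsa's covering lemma). If $H$ is the stabiliser of $A+B$ then $|A+B|\geq|A|+|B|-|H|$ (Kneser). We also use John's ellipsoid theorem, Minkowski's second theorem, and two further results. The first is a weak form of \cite[Theorem 1.1]{sanders}, and the second is \cite[Theorem 7]{seysen}.

\begin{proposition}[Sanders]\label{sanders}
If $K$ is large and $A$ has doubling at most $K$, then $2A-2A$ contains a proper coset progression of dimension at most $\log^7K$ and size at least $\exp(-\log^7K)|A|$.
\end{proposition}

\begin{proposition}[Seysen]\label{seysen}
Every Euclidean lattice of rank $d\geq1$ has a basis $(b_i)$, with dual basis $(b_i^*)$, such that $|b_i||b_i^*|\leq\exp(O(\log^22d))$ for all $i$.
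\end{proposition}

\section{Covering by about $2K$ translates.}\label{sec-cover}

In this section $K$ is large and $A$ has doubling at most $K$. We shall prove the following.

\begin{proposition}\label{cover}
We have $A\subseteq X+P$, where $X\subseteq A$, $|X|\leq2K+O(K/\log^5K)$, and $P$ is a centred progression of dimension at most $K^{0.96}$ and size at most $\exp(K^{0.96})|A|$.
\end{proposition}

Put
\[ L=\lceil K^{1/20}\rceil,\qquad D=K/L,\qquad \eta=\log^{-5}K,\qquad \varepsilon=K^{-1/10}. \]
We start with a relative form of the principle that popular differences have small additive dimension; compare \cite{SY,sanders-shkredov}.

\begin{lemma}\label{popular}
Let $Y,Q\subseteq G$ be finite and non-empty, with $|Y+Q|\leq M|Q|$, and let $0<\delta\leq1$. There is a set $T$ with $|T|\leq\delta^{-1}\log_2M$ such that every $v$ with $|Y\cap(Y+v)|\geq\delta|Y|$ lies in $\Sigma_1(T)+Q-Q$.
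\end{lemma}

\begin{proof}
Take a maximal set $T$ of such $v$ for which the $2^{|T|}$ translates of $Q$ by subset sums of $T$ are pairwise disjoint. Maximality gives the inclusion.

Let $y\in Y$, $q\in Q$ and $\xi_v\in\{0,1\}$ ($v\in T$) be independent and uniform, and let $\Ent$ denote entropy to base $2$. Direct calculation gives
\[ \Ent(y+\xi_vv)-\Ent(y)=1-|Y\cap(Y+v)|/|Y|\leq1-\delta. \]
For independent variables one has $\Ent(u+u'+u'')-\Ent(u+u')\leq\Ent(u+u'')-\Ent(u)$ (see \cite{KV}). Hence
\[ \log_2|Q|+|T|=\Ent\Big(q+\sum\xi_vv\Big)\leq\Ent\Big(y+q+\sum\xi_vv\Big)\leq\log_2|Y+Q|+(1-\delta)|T|, \]
which is the required bound.
\end{proof}

\begin{lemma}\label{crude}
We have $A\subseteq X+P$, where $X\subseteq A$, $|X|\leq12KL^2$, and $P$ is centred, of dimension at most $D\log^8K$ and size at most $\exp(D\log^8K)|A|$.
\end{lemma}

\begin{proof}
Let $Q$ be given by Proposition \ref{sanders}, so that $|Q|\leq K^4|A|$ and $|2A+Q|\leq K^6|A|$. Apply Lemma \ref{popular} with $\delta=1/D$ to both $Y=A$ and $Y=2A$. We get $P_0=\Sigma_1(T)+Q-Q$, with $|T|=O(D\log^7K)$, such that for $v\notin P_0$ the set $A(v)=A\cap(A+v)$ satisfies
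\[ |A(v)|<|A|/D,\qquad |A+A(v)|\leq|2A\cap(2A+v)|<L|A|. \]
Here we used the inclusion $A+A(v)\subseteq2A\cap(2A+v)$ of Katz and Koester \cite{KK}. If $A(v)$ had $2L$ elements with all differences outside $P_0$, the first inequality would give $|A+A(v)|\geq(2L-2L^2/D)|A|\geq L|A|$. So for $v\notin P_0$ the set $A(v)$ is covered by $2L$ translates of $P_0$.

Take a maximal subset of $A$ with all differences outside $P_0$. If it has fewer than $m=\lceil2K\rceil$ elements we are done. Otherwise let $x_1,\dots,x_m$ belong to it. The sets $x_i+A$ lie in $2A$, so for some $i$ at most $|A|/2$ elements of $x_i+A$ belong to no other $x_j+A$. Thus half of $A$ is covered by the sets $A(x_j-x_i)$, $j\neq i$, and hence by $6KL$ translates of $P_0$. Some $\lceil D\rceil$ of these translates cover a set $A'\subseteq A$ with $|A'|\geq|A|/12L^2$. If $T'$ is the set of their centres, then $A'-A'\subseteq P:=2P_0+\Sigma_1(T')$. Now apply Ruzsa's covering lemma to $A$ and $A'$.
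\end{proof}

Suppose that $A\subseteq X+P$ with $P$ centred. For a finite set $T$ containing $0$, let $\cG_T$ be the graph on $X$ in which distinct $x,x'$ are adjacent when $x-x'\in42P+T-T$.

\begin{lemma}\label{merge}
If $\cG_T$ has $m$ non-isolated vertices, then $A\subseteq X'+43P+\Sigma_1(T)$ for some $X'\subseteq X$ with $|X'|\leq|X|-m/2$.
\end{lemma}

\begin{proof}
Properly two-colour a spanning tree of each non-trivial component, and delete the larger colour class. Each deleted vertex has a surviving neighbour.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cover}]
Start from Lemma \ref{crude}. As long as some $T$ with $|T|\leq3D$ gives more than $2\eta|X|$ non-isolated vertices, apply Lemma \ref{merge}. This stops after $O(\log^6K)$ rounds. The final $P$ has dimension $O(D\log^8K)$ and size at most $\exp(O(D\log^{14}K))|A|$, which is small enough. It remains to bound $|X|$. Partition $A$ into sets $A_x$ ($x\in X$) with $x\in A_x\subseteq x+P$.

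\emph{Regular points.} Let $B$ be the set of $a\in A$ with $|A\cap(a+10P)|\geq|A|/D$. A maximal disjoint family of sets $a+10P$, $a\in B$, has at most $D$ members. Thus $B\subseteq T_0+20P$ for a set $T_0\ni0$ with $|T_0|\leq D+1$.

Form $T$ by adding to $T_0$ each point of $X$ independently with probability $L^{-4}$. The expected number of points added is at most $12D/L$, so $|T|\leq3D$ except with probability at most $12/L\leq\eta$. The expected number of non-isolated vertices of $\cG_T$ is therefore at most $3\eta|X|$.

Call $x\in X$ \emph{regular} if it is isolated with probability at least $\frac12$ and $A_x\cap B=\emptyset$. The points $x$ with $A_x\cap B\neq\emptyset$ lie in $T_0+21P$, so they always form a clique. Consequently the set $X_0$ of regular points satisfies
\begin{equation}\label{irregular}
|X\setminus X_0|\leq6\eta|X|+1.
\end{equation}
For regular $x$ we have $|A_x|<|A|/D$, and
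\begin{equation}\label{separated}
x-x'\notin42P+T_0-T_0\qquad\text{for all }x'\in X\setminus\{x\}.
\end{equation}

\emph{Regular points satisfy few relations.} For regular $x$, let $Y_x$ be the set of $y\in X$ such that
\[ x+y\in g(y)+h(y)+4P\qquad\text{for some }g(y),h(y)\in X\setminus\{x\}. \]
If $\{y,g(y)\}\subseteq T$, then $x$ is adjacent to $h(y)$. Since $(1-L^{-8})^{L^8}<\frac12$, a maximal disjoint family of sets $\{y,g(y)\}$ has fewer than $L^8$ members. The same holds with $h$ in place of $g$. Let $U$ be the union of the members of these two families, so that $|U|\leq4L^8$. If $y\in Y_x\setminus U$ then $g(y),h(y)\in U$, and so $y\in U+U-x+4P$. Hence $Y_x$ is covered by $20L^{16}$ translates of $4P$.

By \eqref{separated}, it follows that $Y_x$ has at most $20L^{16}=o(K)$ regular points. Also, a translate of $5P$ contains at most $|A|/D$ points of $A\setminus B$. Therefore the set $E_x=\bigcup_{y\in Y_x}A_y\setminus B$ satisfies
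\begin{equation}\label{Ex}
|E_x|+|A_x|\leq(20L^{16}+1)|A|/D\leq\varepsilon|A|.
\end{equation}

\emph{Counting sums.} Call a pair $\{x,y\}$ of distinct regular points \emph{good} if $x+y\in x'+y'+4P$, with $x',y'\in X$, forces $\{x',y'\}=\{x,y\}$. By \eqref{separated}, the pair is good whenever $y\notin Y_x$. Let $B'$ be the union of the $A_y$ with $y$ irregular, and write $|B'|=\beta|A|$. We claim that the sets
\[ A_x+A_y\quad(\{x,y\}\text{ good}),\qquad x+(B'\setminus E_x)\quad(x\text{ regular}) \]
are pairwise disjoint. By the definition of a good pair, a set of the first kind meets no other set in the list. Suppose that $x+a=x'+a'$, with $x\neq x'$ regular, $a\in A_y\setminus E_x$, $a'\in A_{y'}\setminus E_{x'}$ and $y,y'$ irregular. Then $y\in Y_x$ and $y'\in Y_{x'}$, so $a,a'\in B$. This contradicts \eqref{separated}, and the claim follows.

Put $u_x=|A_x|/|A|$ and
\[ \Delta_{xy}=\frac{|A_x+A_y|}{|A|}-\frac{u_x+u_y}2\geq\frac{|u_x-u_y|}2. \]
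By \eqref{Ex}, the sum of $u_y$ over the good partners $y$ of a regular point is at least $1-\beta-\varepsilon$. Adding up the cardinalities of our disjoint subsets of $2A$ gives
\begin{equation}\label{key}
K\geq\tfrac12|X_0|(1+\beta-3\varepsilon)+\sum_{\{x,y\}\text{ good}}\Delta_{xy}.
\end{equation}
Together with \eqref{irregular}, this shows that $|X|\leq2K+O(\eta K)$.
\end{proof}

\section{The structure of nearly extremal sets.}\label{sec-stab}

Suppose that the upper bounds of Theorem \ref{thm-exact} fail for arbitrarily large $K$. In this section and the next we fix a sequence of counterexamples $(G,A,K)$ with $K\to\infty$, and $o(\cdot)$ refers to this sequence.

A union of $M$ translates of $P$ lies in a coset progression of dimension $\dim P+M$ and size $2^M\size(P)$, while $f(K)=2^{2K+o(K)}$. Our counterexamples therefore have the following property.

\begin{quote}
$(*)$ If $A$ is covered by $M$ translates of a coset progression of dimension $o(K)$ and size at most $e^{o(K)}|A|$, then $M\geq(2-o(1))K$.
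\end{quote}

\begin{proposition}\label{stable}
There is a finite subgroup $H\leq G$ such that $A$ meets $N=(2+o(1))K$ cosets of $H$, and $|A|=(1-o(1))N|H|$.
\end{proposition}

\begin{proof}
We keep the notation of the preceding proof. By $(*)$, both $|X|$ and $|X_0|$ are $(2+o(1))K$. Then \eqref{key} gives $\beta=o(1)$ and $\sum\Delta_{xy}=o(K)$. Choose a regular $x$ for which the sum of $\Delta_{xy}$ over its good partners $y$ is $o(1)$. There are $(2+o(1))K$ partners, and their weights $u_y$ sum to $1-o(1)$, so $u_x=(1+o(1))/2K$. By Markov's inequality there is a set $X_1$ of $(2+o(1))K$ partners on which $\Delta_{xy}=o(1/K)$ uniformly.

For $y\in X_1$, each of $A_x$, $A_y$ and $A_x+A_y$ has $(1+o(1))|A|/2K$ elements. By Kneser's theorem $A_x+A_y$ is a single coset of a subgroup $H$, and each of $A_x$, $A_y$ fills a proportion $1-o(1)$ of a coset of $H$. In particular $H=A_x-A_x$. Thus $H$ does not depend on $y$, it lies in $2P$, and $|A|=(2+o(1))K|H|$. We must show that $A$ meets at most $(2+o(1))K$ cosets.

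Let $T$ now consist of $0$ and the irregular points, so that $|T|=o(K)$. By Lemma \ref{merge} and $(*)$, the graph $\cG_T$ has $o(K)$ non-isolated vertices. Remove these from $X_1$.

Choose one point $z\in A$ from each of the $N$ cosets which meet $A$, and define $x(z)$ by $z\in A_{x(z)}$. Consider the pairs $(z,y)$, with $y\in X_1$, for which either $x(z)$ is irregular or $\{x(z),y\}$ is good. There are $(2-o(1))KN$ of them. For each, the coset $z+y+H$ contains the subset $z+A_y$ of $2A$, which has $(1-o(1))|H|$ elements.

No coset arises from more than two pairs. Indeed, if $(z,y)$ and $(z',y')$ give the same coset, then
\[ x(z)+y\in x(z')+y'+4P. \]
If $\{x(z),y\}$ is good, this forces $y'\in\{x(z),y\}$. If $x(z)$ and $x(z')$ are both irregular, it forces $y'=y$, as $y$ is isolated in $\cG_T$. Finally, the coset and $y'$ determine $z'$.

We conclude that $K|A|\geq(1-o(1))KN|H|$, as required.
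\end{proof}

\section{The exact size.}\label{sec-exact}

We need two lemmas about an arbitrary set $S$ of $N$ points in an abelian group. A \emph{block} is a subset of $S$ of one of three kinds, the points listed being distinct:
\begin{itemize}
\item a \emph{parallelogram} $\{a,b,c,e\}$, with $a+b=c+e$;
\item a \emph{triple} $\{a,b,c\}$, with $a+b=2c$, in which case $c$ is a \emph{midpoint};
\item a \emph{twin} $\{a,b\}$, with $2a=2b$.
\end{itemize}
A \emph{forest} is a sequence of blocks, each meeting the union of its predecessors in at most one point. A \emph{cube} is a coset progression with trivial subgroup and all $L_i$ equal to $2$.

\begin{lemma}\label{forest}
If $S$ has a forest of $p$ parallelograms, $q$ triples and $r$ twins, then $S$ lies in a coset progression of dimension at most $N-1-p-q-r$ and size at most $2^{N-1-p}(3/4)^q$. If $q=r=0$ this may be taken to be a cube.
\end{lemma}

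\begin{proof}
If two progressions $Q,Q'$ share a point $z$, then $Q\cup Q'\subseteq Q+Q'-z$. Build $S$ from one point by adjoining single points, and blocks which meet the current set in exactly one point. A single point costs one dimension and a factor $2$ in size. A parallelogram brings three new points for two dimensions and a factor $4$. A triple brings two for one dimension and a factor $3$. A twin, being a coset, brings one for no dimension and a factor $2$.
\end{proof}

\begin{lemma}\label{badpairs}
Let $N-1-s$ be the least dimension of a cube containing $S$. Then the number $b$ of pairs of points which lie in a common parallelogram is $O(s^2)$.
\end{lemma}

\begin{proof}
Let $U$ be the union of a forest of parallelograms to which no further parallelogram can be added. Then $|U|\leq4s$ by Lemma \ref{forest}, and every parallelogram has at least two points in $U$. We may thus assume that $s\geq1$.

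A parallelogram with at least three points in $U$ lies in $U_1=S\cap(U+U-U)$. Since $\{-u,0,u,2u\}$ is a cube of dimension $2$, the set $U_1$ lies in a cube of dimension $8s$. So $S$ lies in a cube of dimension $8s+N-|U_1|$, whence $|U_1|\leq9s+1$.

Any other parallelogram consists of $u,u'\in U$ and $x,y\notin U$, with $x+y=u+u'$ or $x-y=u-u'$. Fix $u,u'$ and one of these equations. Each point is in at most two solutions $\{x,y\}$. No two solutions are disjoint, or they would form a parallelogram outside $U$. So there are at most three solutions, and $O(s^2)$ such parallelograms in all.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm-exact}]
Take $H$ from Proposition \ref{stable}, and let $S$ be the image of $A$ in $G/H$. For $x\in S$ let $A^x$ be the part of $A$ in the coset $x$, and put
\[ w_x=|A^x|/|H|,\qquad W=\sum_xw_x=|A|/|H|,\qquad \omega=N-W=o(N). \]
We obtain a contradiction if we place $S$ in a coset progression of dimension at most $2K-2$ and size at most $f(K)W$. From \eqref{def-f},
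\begin{equation}\label{f-lower}
f(K)\geq\frac9{16}\cdot\frac{2^t}{t+1}\ \text{ always},\qquad f(K)\geq\frac{2^t}{t+1}\ \text{ in the long range}.
\end{equation}
As $W=(1+o(1))t$, size $2^{t-1}$ is always small enough, and size $\frac34\cdot2^t$ is small enough in the long range.

The ratio $|A^x+A^y|/|H|$ is at least $\max(w_x,w_y)$, and it equals $1$ if $w_x+w_y>1$. In all cases it is therefore at least $1-2(1-w_x)(1-w_y)$. Let $s,b$ be as in Lemma \ref{badpairs}. Let $\sigma|H|$ be the number of elements of $2A$ whose coset is not a sum of two distinct points of $S$. Pairs which lie in no parallelogram have distinct sums, so
\begin{equation}\label{count}
KW\geq\binom N2-\omega^2-b+\sigma\geq\frac{(N-1)W}2+\frac{\omega N}3-b+\sigma.
\end{equation}

We have $s=o(K)$, since otherwise the cube containing $S$ would be small enough along a subsequence. Then \eqref{count} and Lemma \ref{badpairs} give $N-1-s\leq2K-(1-o(1))s$. If $s\geq3$ this is at most $2K-2$, and again the cube suffices. So $s\leq2$, and
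\begin{equation}\label{close}
b=O(1),\qquad 2K\geq N-1-o(1),\qquad t\geq N-2.
\end{equation}
We next find a forest of at most two blocks for which the size in Lemma \ref{forest} is at most $f(K)W$. One configuration will have to be treated by hand.

\emph{Case 1: $S$ contains a parallelogram.} This block gives size $2^{N-2}$, which suffices if $t\geq N-1$. If $t=N-2$ then $K<(N-1)/2$, so \eqref{count} gives $\omega<1$ and $W\geq t+1$. By \eqref{close}, $K$ is in the long range, so $f(K)W\geq2^t=2^{N-2}$ by \eqref{f-lower}.

In the remaining cases $b=0$, so $t\geq N-1$ by \eqref{count}. The empty forest suffices if $t\geq N$, so we assume that $t=N-1$.

\emph{Case 2: there is no parallelogram, and $K$ is in the long range.} A triple would give size $\frac34\cdot2^t$, which suffices. If there is no triple, then any $x$ with $w_x>\frac12$ shows that $\sigma\geq1$. The first inequality in \eqref{count} now yields
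\[ 0>\Big(K-\frac N2\Big)W\geq(\omega-1)\Big(\frac N2-\omega-1\Big), \]
so that $\omega<1$. Hence $A^x+A^y$ is a full coset whenever $x\neq y$, and $KW\geq\binom N2+1=(t^2+t+2)/2$. This says that $f(K)W\geq2^t$, so the empty forest suffices.

\emph{Case 3: there is no parallelogram, and $K$ is in the short range.} Now $K<(N-1)/2+1/N$, so \eqref{count} gives $\omega<3/N$. Thus $2A$ is a union of cosets of $H$, and
\[ \binom N2\leq|S+S|\leq KW<\binom N2+1. \]
It follows that $f(K)W\geq\frac9{16}2^t$, and that every point of $S$ is a midpoint of a triple. If two triples share at most one point, they form the forest we want.

Otherwise the triples pairwise share two points. As they cover more than four points, they all contain the same pair $\{y,z\}$. So $2x=y+z$ for every other $x\in S$, and $2y=z+x_0$ for one such point $x_0$. Translate so that $x_0=0$. Then $3y=0$ and $S=\{0,y,2y,x_1,\dots,x_{N-3}\}$, where $2x_i=0$. This set lies in
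\[ \{l_1(y+x_1)+l_2(y+x_2):0\leq l_1,l_2<3\}+\langle x_3,\dots,x_{N-3}\rangle, \]
because $(l_1,l_2)=(2,2),(2,0),(1,2),(2,1)$ give $y,2y,x_1,x_2$ respectively. The dimension is $2$ and the size is at most $9\cdot2^{N-5}=\frac9{16}2^t$. So this configuration is not a counterexample.

\emph{The dimension.} Enlarging our forest does not increase the size in Lemma \ref{forest}. Call $x\in S$ \emph{degenerate} if $2x=y+z$ for some $y,z\in S\setminus\{x\}$, possibly equal.

Suppose that at least $N/10$ points are degenerate. Then any forest whose union $U$ has bounded cardinality can be extended. Indeed, for degenerate $x\notin U$ the block $\{x,y,z\}$ will do unless $2x\in U+U$; and if $2x\in U+U$ for all these $x$, then two of them form a twin. We can therefore enlarge our forest to three blocks. The dimension is then at most $N-4$, which is at most $2K-2$ by \eqref{close}.

Suppose instead that fewer than $N/10$ points are degenerate. Each non-degenerate $x$ contributes at least $w_x$ to $\sigma$, in a coset of its own. So $\sigma\geq3W/4$, and \eqref{count} gives $2K\geq N$. If $S$ has any block, we may take our forest to be non-empty, and the dimension is at most $N-2\leq2K-2$. If $S$ has no block, then $b=0$ and $\sigma\geq W$, so \eqref{count} gives $N-1\leq2K-2$.

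In every case we have reached a contradiction.
\end{proof}

The lower bounds in Theorem \ref{thm-exact} are proved in \S\ref{sec-remarks}.

\section{Reducing the dimension.}\label{sec-dim}

We turn to Theorem \ref{thm-proper}. The usual way to make a progression proper is to factor out its short relations \cite{bilu,TV-john}. We factor them all out before choosing a basis, so that the loss incurred in choosing one is paid only once.

\begin{lemma}\label{quotient}
Let $\Gamma$ be a lattice in a Euclidean space of dimension $d$, let $\phi:\Gamma\to G$ be a homomorphism, let $H\leq G$ be finite, and let $\rho>0$. There is a subspace $U$, containing every vector of $\Lambda=\phi^{-1}(H)$ of length at most $\rho$, with the following properties. The orthogonal projection $\Gamma'$ of $\Gamma$ to $U^\perp$ is a lattice, and $H'=\phi(\Gamma\cap U)+H$ is finite. The induced map $\phi':\Gamma'\to G/H'$ is injective on vectors of length at most $\rho/2$. For each $z\in\Gamma'$ the coset $\phi'(z)$ lies in
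\[ \phi(\{v\in\Gamma:|v|\leq|z|+d\rho\})+H. \]
\end{lemma}

\begin{proof}
Start with $U=\{0\}$. While some vector of $\Lambda\setminus U$ is within distance $\rho$ of $U$, adjoin it to $U$. The final $U$ is spanned by vectors of $\Lambda$, so $\Gamma'$ is a lattice and $H'$ is finite. The kernel of $\phi'$ is the projection of $\Lambda$, which has no non-zero vector of length at most $\rho$. The vectors adjoined have Gram--Schmidt lengths at most $\rho$, so every point of $U$ is within $d\rho$ of $\Lambda\cap U$. This gives the last assertion.
\end{proof}

In the next lemma we use a Seysen basis to compare a convex body with a box, as Berg and Henk did in \cite{BH}.

\begin{lemma}\label{rank}
Let $\Gamma,\phi,H$ be as above, with $d\geq1$. Let $B$ be a symmetric convex body such that $B\cap\Gamma$ spans the space, and let $\ell\geq1$ be an integer. Suppose that $\ell B$ contains $k\geq0$ independent vectors of $\phi^{-1}(H)$. Then there is a centred progression $P'$ of dimension at most $d-k$ such that $\ell P'$ is proper and
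\[ \phi(B\cap\Gamma)+H\subseteq P'\subseteq\phi(\tau B\cap\Gamma)+H, \]
for some integer $\tau\leq\ell\exp(O(\log^22d))$.
\end{lemma}

\begin{proof}
By John's theorem we may choose the Euclidean norm so that the unit ball lies between $B$ and $\sqrt d\,B$. Let $\kappa\geq1$ be the bound in Proposition \ref{seysen} for ranks up to $d$, and apply Lemma \ref{quotient} with $\rho=2\ell d\kappa$. Then $\Gamma'$ has rank at most $d-k$. Take a basis $(b_i)$ of $\Gamma'$ from Proposition \ref{seysen}, and put $L_i=\lfloor|b_i^*|\rfloor$.

The set $\{\sum l_ib_i:|l_i|\leq L_i\}$ contains all vectors of $\Gamma'$ of length at most $1$. These span $U^\perp$, so each $L_i\geq1$. The elements of this set have length at most $d\kappa=\rho/2\ell$. By Lemma \ref{quotient}, the union $P'$ of the corresponding cosets of $H'$ has the stated properties.
\end{proof}

We also need a weighted version of Freiman's dimension lemma \cite{freiman}.

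\begin{lemma}\label{freiman-lemma}
Let $A$ have doubling at most $K$. Let $\psi:A\to\R^r$ satisfy $\psi(a_1)+\psi(a_2)=\psi(a_3)+\psi(a_4)$ whenever $a_1+a_2=a_3+a_4$. If $\psi(A)$ affinely spans $\R^r$, then $r\leq2K-2$.
\end{lemma}

\begin{proof}
Triangulate the convex hull of $\psi(A)$, using all points of $\psi(A)$ as vertices. Each vertex has degree at least $r$. The points $2u$ and $u+v$, as $u$ runs over vertices and $uv$ over edges, are distinct. The map which $\psi$ induces on $2A$ takes the value $u+v$ at least $\frac12(|\psi^{-1}(u)|+|\psi^{-1}(v)|)$ times, and this also holds for $u=v$. Summing gives $|2A|\geq(1+r/2)|A|$.
\end{proof}

\begin{proposition}\label{dimension}
Let $A$ have doubling at most $K$, and put $n=\lfloor2K\rfloor-2$. Suppose that $A\subseteq X+P$, where $X\subseteq A$ and $P$ is centred of dimension $d$. Put $d_1=d+4\max(0,|X|-1+d-n)$. Then $A\subseteq X'+P'$, where $X'\subseteq X$, the progression $P'$ is centred and proper, and
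\[ |X'|-1+\dim P'\leq n,\qquad\dim P'\leq d_1,\qquad|P'|\leq e^{O(d_1\log^2(d_1+2))}\size(P). \]
\end{proposition}

\begin{proof}
Translate so that $0\in X$, and write $P=\phi_0(B_0\cap\Z^d)+H$, where $B_0$ is the box of $P$. For $a\in A$ choose $x(a)\in X$ and $p(a)\in B_0\cap\Z^d$ with $a\in x(a)+\phi_0(p(a))+H$, taking $x(a)=a$ and $p(a)=0$ if $a\in X$. Let $V$ be the real span of the $p(a)$, and put
\[ \tilde a=(e_{x(a)},p(a))\in\R^{X\setminus\{0\}}\times V, \]
where $e_0=0$ and the other $e_x$ are the standard basis vectors. The $\tilde a$ affinely span this space, which has dimension $m=|X|-1+\dim V$.

Let $R$ be spanned by the vectors $\tilde a_1+\tilde a_2-\tilde a_3-\tilde a_4$ with $a_1+a_2=a_3+a_4$. Lemma \ref{freiman-lemma}, applied to $a\mapsto\tilde a+R$, shows that $\dim R\geq m-n$. Choose $k=\max(0,m-n)$ independent vectors of this form. They involve the coordinates of a set $F\subseteq X\setminus\{0\}$ with $|F|\leq4k$. Take
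\[ \Gamma=\Z^F\times(\Z^d\cap V),\qquad B=[-1,1]^F\times(B_0\cap V),\qquad\phi(c,p)=\sum_{x\in F}c_xx+\phi_0(p). \]
The chosen vectors lie in $4B\cap\phi^{-1}(H)$. Lemma \ref{rank}, with $\ell=4$, gives a proper $P'\subseteq\tau(\Sigma_1(F)+P)$ of dimension at most $|F|+\dim V-k$. (If $\Gamma$ is trivial, take $P'=H$.) The conclusions hold with $X'=X\setminus F$.
\end{proof}

\section{Making the progression proper.}\label{sec-proper}

Applying Lemma \ref{rank} in dimension $n$ would cost a factor $\exp(O(n\log^2n))$ in size. The next result avoids this. Throughout the section $n$ is a large integer.

\begin{proposition}\label{proper}
Let $X\subseteq G$ be finite and non-empty, and let $P$ be a centred progression. Suppose that $|X|-1+\dim P\leq n$ and $\dim P\leq n/\log^4n$. Then $X+P$ lies in a proper coset progression of dimension at most $n$ and size at most $e^{O(n)}\size(P)$.
\end{proposition}

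The proof depends on how fast the multiples of $\Sigma_1(X)+P$ grow. Our first lemma deals with slow growth.

\begin{lemma}\label{slow}
Let $P$ be centred, of dimension at most $n$. There are an integer $m\geq0$ and a proper coset progression $Q$ such that
\[ P\subseteq Q\subseteq n^7P,\qquad\dim Q\leq4m,\qquad|n^7P|\geq n^m|P|. \]
\end{lemma}

\begin{proof}
Write $P=\phi(B\cap\Z^d)+H$, and choose a Euclidean norm whose unit ball lies between the box $B$ and $\sqrt n\,B$. Apply Lemma \ref{quotient} with $\rho=n^5$. Vectors of $\Gamma'$ of length at most $14n^4$ then give distinct cosets of $H'$, all contained in $n^7P$. Those of length at most $1$ give cosets which cover $P$.

Let $m$ be the rank of $\Gamma'$, and let $\mu_1\leq\dots\leq\mu_m\leq1$ be its successive minima. Take independent vectors attaining these minima, and a basis $b_1,\dots,b_m$ of $\Gamma'$ which defines the same flag of subspaces. Its Gram--Schmidt lengths $h_i$ satisfy $h_i\leq\mu_i$, and $\prod(\mu_i/h_i)\leq m^{m/2}$ by Minkowski's second theorem. Let $k_i$ be the least integer with $n^{k_i}h_i\geq n\mu_i$. Then $k_i\geq1$ and $n^{k_i}h_i<n^2\mu_i$, and so $\sum k_i\leq3m$.

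We work in the orthonormal Gram--Schmidt coordinates. For $0\leq k\leq k_i$, subtract from $n^kb_i$ an integer combination of $b_1,\dots,b_{i-1}$ to get a vector $g_{ik}$ whose $l$th coordinate has modulus at most $h_l/2$ for all $l<i$. Then $|g_{ik}|\leq2n^2\mu_i$. Working downwards from $i=m$, we see that each $z\in\Gamma'$ has a unique expression
\[ z=\sum_{i,k}c_{ik}g_{ik},\qquad c_{ik}\in\Z,\qquad 0\leq c_{ik}<n\ \text{ for }k<k_i. \]
Write $c_i=c_{ik_i}$. If $|z|\leq1$, then the $i$th coordinate of this equation gives
\[ |c_i|n^{k_i}h_i\leq1+n^{k_i}h_i+\frac{\mu_i}2\Big(\sum_{l>i}|c_l|+3n^2\Big). \]
Divide by $n^{k_i}h_i\geq n\mu_i$. Downward induction on $i$ then shows that $|c_i|\leq4n/\mu_i$.

The vectors with $|c_i|\leq4n/\mu_i$ for all $i$ form a proper progression in $\Gamma'$ of dimension at most $4m$. They have length at most $8n^4+6n^4$. Let $Q$ be the union of the corresponding cosets of $H'$.

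For the last claim, note that each point of $U^\perp$ is within $n/2$ of $\Gamma'$. Rounding the grid $\{0,2n,\dots,2n(n-1)\}^m$ gives $n^m$ points of $\Gamma'$, of length at most $3n^3$ and at mutual distances greater than $2$. The unit balls about these points yield $n^m$ disjoint translates of $P$ inside $n^7P$.
\end{proof}

\begin{lemma}\label{tiling}
Suppose that $|X|\leq n+1$, that $P$ is centred, and that $n^3P$ is proper. Then $X+P$ is covered by at most $|X|$ pairwise disjoint translates of $2nP$.
\end{lemma}

\begin{proof}
Write $P=\phi(B\cap\Z^d)+H$ with $B=\prod[-L_i,L_i]$. Join $x,x'\in X$ when $x-x'\in8nP$, and choose a root $x_0$ in each component of this graph. Every $x$ in that component lies in $x_0+\phi(c_x)+H$ for some $c_x\in8n^2B\cap\Z^d$.

Tile $\Z^d$ by a grid of translates of $2nB\cap\Z^d$. In the $i$th coordinate there are $4nL_i+1$ choices for the offset, and at most $2L_i(n+1)$ of them cut one of the boxes $c_x+B$. So we can arrange that each $c_x+B$ lies in a single tile $z_x+2nB$. Cover $x+P$ by $x_0+\phi(z_x)+2nP$.

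Within one component these sets are equal or disjoint, since the tiles used lie in $n^3B$. The set assigned to $x$ lies in $x+4nP$, so sets from different components are disjoint.
\end{proof}

Call $(X,P)$ \emph{tidy} if $0\in X$, the progression $P$ is centred and proper, and the translates $x+P$ ($x\in X$) are pairwise disjoint. Call a finite set $J$ \emph{free} for $(X,P)$ if no non-trivial combination of its elements, with integer coefficients in $[-7,7]$, lies in $2X-2X+4P$. Put
\[ j=\lceil30\log n\rceil,\qquad C_1=12\cdot100^{36}. \]
The next lemma deals with rapid growth.

\begin{lemma}\label{fast}
Let $(X,P)$ be tidy, and let $J$ be a set of $j$ elements which is free for it. Suppose that $|X|-1+j+\dim P\leq n$, that $\dim P\leq2n/\log^4n$, and that
\[ |n^7(\Sigma_1(X\cup J)+P)|>C_1^n|P|. \]
Then $(X\cup J)+P$ lies in a proper coset progression of dimension at most $n$ and size at most $2^n|P|$.
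\end{lemma}

\begin{proof}
Put $Y=X\setminus\{0\}$ and $Z=2P+\Sigma_{2n^2}(J)$. Freeness implies that $J$ is disjoint from $X$. Let $I\subseteq Y$ be maximal such that no non-trivial combination of its elements with coefficients in $[-6,6]$ lies in $2Z$. Each $a\in Y$ satisfies $ka\in\Sigma_6(I)+2Z$ for some $1\leq k\leq6$. Division with remainder gives
\begin{equation}\label{remainder}
n^7(\Sigma_1(X\cup J)+P)\subseteq\Sigma_5(Y)+\Sigma_{6n^8}(I)+3n^8Z.
\end{equation}

Let $q=\lfloor n^{1/4}\rfloor$. Let $F\subseteq\{0,\dots,q-1\}^I$ be maximal such that $\sum_{a\in I}(c_a-c_a')a\notin2Z$ for distinct $c,c'\in F$. The sums $\sum_{a\in I}c_aa$ with $0\leq c_a<q$ are covered by $|F|$ translates of $2Z$. Since $q^{36}>12n^8$, expansion in base $q$ shows that $\Sigma_{6n^8}(I)$ is covered by $|F|^{36}$ translates of $n^9Z$. Also $|n^{10}Z|\leq e^{o(n)}|P|$. So \eqref{remainder} gives $C_1^n\leq12^n|F|^{36}$. As $|F|\leq q^{|I|}$, we obtain
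\[ |F|\geq100^n,\qquad|I|\geq n/\log n. \]

Write $I'=Y\setminus I$. Choose $R_{ab}\in\{0,1\}$ independently and uniformly for $(a,b)$ in $(I'\times I)\cup(Y\times J)$, and put $R_{ab}=0$ for all other $a,b\in Y\cup J$. Define $v_a$, first on $J$, then on $I$ and then on $I'$, by
\[ a=v_a+\sum_bR_{ab}v_b. \]
The progression $\sum_a\{0,v_a\}+P$ contains $(X\cup J)+P$ and has the required dimension and size. We show that it is proper with probability $1-o(1)$.

For an integer vector $\lambda$ indexed by $Y\cup J$ we have $\sum\lambda_aa=\sum y_bv_b$, where
\[ y_b=\lambda_b+\sum_a\lambda_aR_{ab}. \]
The map $\lambda\mapsto y$ is a bijection on integer vectors. So properness can fail only if there is a \emph{collision}, meaning a vector $\lambda\neq0$ with $\sum\lambda_aa\in2P$ and $|y_b|\leq1$ for all $b$. The entries of a collision have modulus at most $1$ on $I'$, at most $n$ on $I$, and at most $2n^2$ on $J$. Hence it satisfies
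\begin{equation}\label{inZ}
\sum_{a\in Y}\lambda_aa\in Z.
\end{equation}
We classify collisions by the number $s$ of their non-zero entries on $I'$.

\emph{Case 1: $s\geq\sqrt n$.} Fix $y|_Y$, in one of at most $3^n$ ways. This fixes $\lambda|_{I'}$. The $\lambda_b$ with $b\in I$ are then independent translates of a binomial variable with parameters $s$ and $\frac12$. This distribution is unimodal, and its point masses are at most $s^{-1/2}\leq1/q$. So if $\Z$ is cut into intervals of $q$ integers, the largest point masses of these intervals have sum at most $4/q$.

Let $E$ be the set of values of $\lambda|_I$ which satisfy \eqref{inZ}. Its translates by the elements of $F$ are disjoint. Hence a product of intervals of $q$ integers contains at most $(2q)^{|I|}/|F|$ points of $E$. The probability that $\lambda|_I\in E$ is therefore at most $8^{|I|}/|F|$. The total probability in this case is at most $(24/100)^n$.

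\emph{Case 2: $3\leq s<\sqrt n$.} Fix $\lambda|_{I'}$, in one of at most $(2n+1)^{\sqrt n}$ ways. Select three $a\in I'$ with $\lambda_a\neq0$, and condition on all other rows of $R$. In a collision each $\lambda_b$ with $b\in I$ is now confined to six consecutive values. By the choice of $I$, at most one such $\lambda|_I$ satisfies \eqref{inZ}. For this vector, each $y_b$ with $b\in I$ takes four values, each with probability at least $\frac18$, and these variables are independent. The total probability is at most $(2n+1)^{\sqrt n}(7/8)^{n/\log n}=o(1)$.

\emph{Case 3: $s\leq2$.} Now $|\lambda_b|\leq3$ on $I$, so $\lambda|_{I'}$ and \eqref{inZ} determine $\lambda|_I$. This leaves at most $(2n+1)^2$ candidates for $\lambda|_Y$, which do not depend on $R$. Fix one.

If $\sum_{a\in Y}|\lambda_a|\geq3$, select elements $a\in Y$ for which the sum of the $|\lambda_a|$ is between $3$ and $5$, and condition on all other rows of $R$. Each $\lambda_b$ with $b\in J$ is confined to eight consecutive values. By freeness, at most one such $\lambda|_J$ gives $\sum\lambda_aa\in2P$. For this vector, the two extreme values of each $y_b$ with $b\in J$ differ by at least $3$, and each has probability at least $\frac18$. So a collision has probability at most $(7/8)^j$.

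If $\sum_{a\in Y}|\lambda_a|\leq2$, then $|\lambda_b|\leq3$ on $J$, and freeness forces $\lambda|_J=0$. As $(X,P)$ is tidy, the combination $\sum\lambda_aa$ cannot be $\pm a$ or $a-a'$. So it is $\pm(a+a')$, where possibly $a=a'$. Then $|y_b|=2$ with probability at least $\frac14$, independently for each $b\in J$.

The total probability in Case 3 is thus at most $(2n+1)^2(7/8)^j=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proper}]
Call $|X|-1+\dim P$ the \emph{total dimension} of $(X,P)$. We can make a pair tidy by applying Lemma \ref{rank} to $P$ with $\ell=n^3$, then applying Lemma \ref{tiling}, and then translating. The new $X+P$ contains a translate of the old one. Neither $|X|$ nor $\dim P$ increases, and $\size(P)$ grows by a factor at most $\exp(O(\dim P\cdot\log^2n))$. We begin by doing this.

Suppose that the total dimension exceeds $n-j$, and pick a set $J\subseteq X\setminus\{0\}$ of $j$ elements. If $J$ is not free for $(X\setminus J,P)$, the offending relation involves a set $F$ of at most $j+4$ non-zero elements of $X$. Replace $(X,P)$ by $(X\setminus F,\Sigma_1(F)+P)$, which has the same total dimension, and tidy again. The relation lets us take $k=1$ in Lemma \ref{rank}, so the total dimension drops.

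After at most $j$ such rounds we have a tidy pair for which either
\begin{itemize}
\item[(a)] the total dimension is at most $n-j$, or
\item[(b)] some $J\subseteq X\setminus\{0\}$ of $j$ elements is free for $(X\setminus J,P)$.
\end{itemize}
Throughout, $\dim P\leq2n/\log^4n$. So $\size(P)$ has grown by at most $\exp(O(n/\log n))$.

Put $\widetilde P=\Sigma_1(X\setminus\{0\})+P$. If $|n^7\widetilde P|\leq C_1^n|P|$, apply Lemma \ref{slow} to $\widetilde P$. Then $n^m\leq C_1^n$, so $4m\leq n$, and $Q$ is the progression we want.

Suppose that $|n^7\widetilde P|>C_1^n|P|$. In case (b), apply Lemma \ref{fast} to $X\setminus J$ and $J$. In case (a), that lemma will apply once we find a set $J$ of $j$ elements which is free for $(X,P)$. We choose its elements one at a time from the group $G_0$ generated by $X$ and $P$, which has more than $C_1^n|P|$ elements. If $J'$ has been chosen so far, the next element $u$ must satisfy
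\[ ku\notin\Sigma_7(J')+2X-2X+4P\qquad(1\leq k\leq7). \]
The set on the right has at most $2^n|P|$ elements, and is a union of cosets of the subgroup $H$ of $P$. The group $G_0/H$ is generated by at most $n$ elements, so multiplication by $k$ is at most $k^n$-to-one on it. At most $7\cdot14^n|P|$ elements $u$ are therefore excluded, and a choice is possible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-proper}]
Let $n=\lfloor2K\rfloor-2$. For large $K$, Propositions \ref{cover} and \ref{dimension} give $A\subseteq X+P$, where $|X|-1+\dim P\leq n$, $\dim P=O(K/\log^5K)$ and $\size(P)\leq e^{o(K)}|A|$. Proposition \ref{proper} completes the proof.

For bounded $K$, the theorem of Green and Ruzsa \cite{GR} places $A$ in a coset progression $Q$ of dimension $O(1)$ and size $O(|A|)$. Apply Proposition \ref{dimension} with $P=Q-Q$ and with $X$ a single point of $A$.
\end{proof}

\section{Examples and further remarks.}\label{sec-remarks}

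We complete the proof of Theorem \ref{thm-exact} by showing that its bounds cannot be lowered.

For any $K\geq1$, let $n=\lfloor2K\rfloor-2$. The simplex $\{0,e_1,\dots,e_n\}\subseteq\Z^n$ has doubling $(n+2)/2\leq K$, and it lies in no coset progression of dimension less than $n$. This settles the dimension in both theorems.

For the size we use the following construction. In the long range it is the known extremal example in $\F_2^m$; see \cite{EZ}.

\begin{proposition}\label{examples}
Let $K\geq2$ and $c<f(K)$. There is a set $A$ of doubling at most $K$ which lies in no coset progression of size at most $c|A|$.
\end{proposition}

\begin{proof}
In the long range let $S=\{0,e_1,\dots,e_t\}\subseteq\F_2^t$, so that $|2S|=\binom{t+1}2+1$. In the short range let
\[ S=\Z/3\Z\cup\{e_1,\dots,e_{t-2}\}\subseteq\Z/3\Z\oplus\F_2^{t-2}, \]
so that $|2S|=\binom{t+1}2$. In both cases $|S|=t+1$ and $t<|2S|/K\leq t+1$. Let $V=\F_2^m$ with $m$ large. Delete points of $\{e_1\}\times V$ from $S\times V$ until a set $A$ of cardinality $\lceil|2S||V|/K\rceil$ remains. Then $A$ has doubling at most $K$, and it still meets $\{e_1\}\times V$.

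A coset progression in an elementary abelian $2$-group is a coset. So in the long range, one which contains $A$ is the whole group, and has size at least $2^t|V|$.

In the short range, write the ambient group as $\Z/3\Z\oplus E$, where $|E|=2^{t-2}|V|$. Let $Q\supseteq A$ have subgroup $H$ and side lengths $L_1,\dots,L_d\geq2$. We claim that $\size(Q)\geq\frac94|E|$. The projection of $Q$ to $E$ is onto, so this is clear if $H$ contains $\Z/3\Z$. Otherwise $H\leq E$. Write $|E/H|=2^k$, so that $d\geq k$. If $\prod L_i<\frac94\cdot2^k$, then either
\begin{itemize}
\item $d=k+1$ and every $L_i$ is $2$, or
\item $d=k$, at most one $L_i$ exceeds $2$, and none exceeds $4$.
\end{itemize}
In either case the map from coefficient vectors $(l_i)$ to $E/H$ is at most two-to-one. But the three points of $\Z/3\Z\subseteq A$ need three different coefficient vectors with the same image. This proves the claim.

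As $m\to\infty$, the ratio of our lower bound to $|A|$ tends to $f(K)$ in both ranges.
\end{proof}

Theorem \ref{thm-exact} becomes false if the progression is required to be proper. In the short-range example, the only further possibility with $\prod L_i<\frac52\cdot2^k$ is $d=k$, with two sides equal to $3$ and the rest equal to $2$. Four coefficient vectors then have the same image in $E/H$. Only three cosets of $H$ lie above that image, so $Q$ is not proper. Thus the optimal bound for proper progressions is at least $\frac{10}9f(K)$ in the short range.

Some lower bound on $K$ is also needed in Theorem \ref{thm-exact}. For $K=15/2$, the construction above can be carried out with $S=\{0,e_1,\dots,e_{14}\}\subseteq\F_2^{14}$. It gives the ratio $2^{14}K/106>1159$, whereas $f(K)=1152$. We have not computed an admissible value of $K_0$.

For proper progressions, our results place the optimal ratio between a constant multiple of $4^K/K$ and $e^{CK}$. We have not been able to close this gap.

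\begin{question}
Does every set $A$ of doubling at most $K$ lie in a proper coset progression of dimension at most $2K-2$ and size $O(4^K/K)|A|$?
\end{question}

\end{document}
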